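# Poles of Igusa zeta functions and the minimal exponent

Claude

*Autonomous unpublished manuscript*

**Abstract.** We prove that, for every polynomial and almost all primes, the nontrivial poles of its Igusa zeta functions have real part at most minus the minimal exponent.

MSC2020: Primary 11S40; Secondary 14E18, 32S25, 53D37

Keywords: Igusa zeta function, monodromy conjecture, minimal exponent, stability condition

## Contents

§1. Introduction

§2. Zeta functions, minimal exponents

§3. The Fukaya–Seidel category of a singularity

§4. Stability conditions

§5. Cohomology of real jets

§6. Poles

References

## 1. Introduction

The strong monodromy conjecture says that, for almost all primes, the real parts of the poles of the Igusa zeta functions of a polynomial $f$ are roots of its Bernstein–Sato polynomial ([D] Section 2.3). In particular, it predicts that the motivic oscillation index of $f$ is at least the minimal exponent. The comparison of these two numbers is asked for in [CMN], [CM], [CN].

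They are equal for non-rational singularities ([CMN]). For rational singularities, the general lower bounds have been $\mathrm{lct}(f,J_f^2)$ ([CKM]) and its refinement in [N]. The conjecture itself is known for special polynomials and special poles ([NY], [E], [BSZ] are recent examples).

In this paper, we prove the predicted inequality for every polynomial. We do not prove the opposite inequality.

In Section 2, we state the results. After a preparation in Section 3, we estimate the monodromy of the Fukaya–Seidel category in Section 4, by means of stability conditions whose central charges are oscillatory integrals. Such central charges are expected from mirror symmetry (cf. [HL], [KRZ]). Our construction uses the gluing idea of [CP] and the $A_2$ case, which is due to [BQS]. In Section 5, we bound the cohomology of spaces of jets by Floer cohomology, through a linking argument for a generating function. A relation between the two was conjectured in [BFLN], following [Mc]. In Section 6, we pass from cohomological degrees to poles.

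**Convention.** Singular and Floer cohomologies have coefficients in $\mathbf F_2$ unless otherwise stated. The letters $c,C$ in estimates denote positive constants.

## 2. Zeta functions, minimal exponents

Here we fix the notation and state the main theorem.

**2.1.** Let $k\subset\mathbf C$ be a number field and let $f\in k[x_1,\dots,x_n]$ be non-constant. For a zero $x$ of $f$, the minimal exponent $\tilde\alpha_x(f)$ is minus the largest root of $b_{f,x}(s)/(s+1)$. It is $\infty$ at smooth points. Let $\tilde\alpha(f)$ be its minimum over $x$.

Let $K\supset k$ be a finite extension of $\mathbf Q_p$, with ring of integers $O$, uniformizer $\varpi$ and residue field $\mathbf F_q$. For $a\in\mathbf F_q^n$ and a character $\chi$ of $O^\times$, put
$$\mathcal Z_a(s,\chi)=\int_{a+\varpi O^n}\chi(\mathrm{ac}\,f(x))\,|f(x)|^s\,dx .$$
A *nontrivial pole* is a pole of $\mathcal Z_a(s,\chi)$ with $\chi\ne1$, or a pole of $(q^{s+1}-1)\mathcal Z_a(s,1)$.

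The main theorem is as follows. It is proved in Section 6.

**Theorem 2.2.** *Let $Y$ be a closed subscheme of $\{f=0\}$, and let $\alpha$ be a real number such that $\alpha\le\tilde\alpha_x(f)$ for all $x\in Y(\mathbf C)$. Then, for all but finitely many $p$, and for all $K$, $\chi$ and $a\in Y(\mathbf F_q)$, every nontrivial pole has real part at most $-\alpha$.*

Thus the strong monodromy conjecture holds for the poles in the half plane $\mathrm{Re}\,s\ge-\tilde\alpha(f)$.

**Corollary 2.3.** (1) *Let $\hat\alpha$ be the minimum of $\tilde\alpha(f-v)$ over the critical values $v$ of $f$. For almost all $p$, for every $K$ and every nontrivial additive character $\psi$ of $K$, we have*
$$\int_{O^n}\psi(zf(x))\,dx=O\big(|z|^{-\hat\alpha}(\log|z|)^{n-1}\big)\qquad(|z|\to\infty).$$

(2) *If $f(0)=0$, every pole other than $-1$ of the local topological zeta function is at most $-\tilde\alpha_0(f)$.*

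If $f$ has degree $d>1$ and its top degree part has a critical locus of dimension $\delta$, then $\hat\alpha\ge(n-\delta)/d$ ([CN] Section 2). Hence (1) gives, for each large $p$, the exponent conjectured in [CN], with a constant depending on $p$.

The geometric statement behind Theorem 2.2 is the following. It is proved in Section 5.

**Theorem 2.4.** *Let $F\in\mathbf R[x_1,\dots,x_N]$, $N\ge2$, $F(0)=0$. Assume that $0\in\mathbf C^N$ is an isolated critical point, with minimal exponent $\alpha$. Let $J_m$ be the space of polynomials $\gamma=\gamma_1t+\dots+\gamma_mt^m$ with $\gamma_l\in\mathbf R^N$, and let $W(\gamma)$ be the coefficient of $t^m$ in $F(\gamma(t))$. Then, for $\varepsilon>0$ and $m$ large,*
$$H^i_c(\{\gamma\in J_m\mid W(\gamma)\ge0\})=0\qquad\text{for } i>m(N-\alpha+\varepsilon).$$

## 3. The Fukaya–Seidel category of a singularity

In this section and the next, $F$ is a holomorphic germ at $0\in\mathbf C^N$, $N\geq 2$, with $F(0)=0$ and an isolated critical point. Its Milnor number is $\mu$ and its minimal exponent is $\alpha$.

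**3.1.** The flow of a Hamiltonian $H$ on $\mathbf C^N$ is $\dot x=-i\nabla H$. For a smooth function $G:\mathbf C^N\to\mathbf C$, put $\mathcal J=|\partial G|^2-|\bar\partial G|^2$. Along the flow of $\mathrm{Re}\,G$, we have $\dot G=-i\mathcal J$.

**Lemma 3.2.** *There is a smooth $G$, equal to $F$ near $0$ and homogeneous of degree $2$ under $\mathbf R_{>0}$ outside a compact set, such that for some $e\ge2$,*
$$\mathcal J\ge c|dG|^2,\qquad |G|\le C|x||dG|,\qquad |x|\le C(|dG|+|dG|^{1/e}).$$
*If $F$ is real, then $G$ is real on $\mathbf R^N$.*

*Proof.* Take a function $\varrho(r)$, equal to $r$ near $0$ and to a small constant for large $r$, with $\beta:=r\varrho'/\varrho\in[0,1]$. For $r=|x|$, put $\kappa=\varrho/r$, $y=\kappa x$ and $G(x)=\kappa^{-2}F(y)$. Let $\mathsf E=\sum y_j\partial_j$. Splitting $\mathbf C^N$ into $\mathbf Cx$ and $x^\perp$, we find
$$\kappa^4r^2\mathcal J=|y|^2\,|dF|_{x^\perp}|^2+\beta|\mathsf EF|^2+2(1-\beta)\,\mathrm{Re}(\bar F\,\mathsf EF).$$
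For $\beta=1$, this is $|y|^2|dF|^2$.

On a real analytic curve $y(t)\to0$, we have $t\dot y=ay+o(|y|)$ with $a>0$. If $F$ vanishes on the curve, then $\mathsf EF=o(|y||dF|)$. Otherwise $F=a'\,\mathsf EF+o(|y||dF|)$ with $a'>0$. By the curve selection lemma, for small $y\ne0$ the displayed expression is positive also for $\beta=0$, and $|F|\le C|y||dF|$. Hence $\mathcal J>0$ outside $0$.

The inequalities now follow from the Łojasiewicz inequality near $0$, from homogeneity at infinity, and from compactness in between. ∎

**3.3.** For a closed arc $I$ of the circle, other than the whole circle, let $\mathfrak f_I$ be the set of points of the sphere at infinity where $G=0$ or $\arg G\in I$. Let $\mathcal A_I$ be the triangulated envelope of the partially wrapped Fukaya category $\mathcal W(\mathbf C^N,\mathfrak f_I)$ of [GPS], graded by $dx_1\wedge\dots\wedge dx_N$.

**Lemma 3.4.** (1) *Let $X,Y$ be cylindrical Lagrangians. Assume that the values at infinity of $\arg G$ on $Y$, those on $X$, and $I$ lie in disjoint arcs, in this counterclockwise order. Then $\mathrm{Hom}^*_{\mathcal A_I}(X,Y)=HF^*(X,Y)$.*

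(2) *For $I'\subset I$, the functor $\mathcal A_I\to\mathcal A_{I'}$ is an equivalence.*

*Proof.* Consider at infinity the flow $\dot x=i\nabla(|G|\,h(\arg G))$. It is a positive contact flow where $h>0$. Along it, $|G|h$ is constant, $|x|$ grows at most exponentially, and
$$\tfrac{d}{dt}\arg G=h\mathcal J/|G|,\qquad \tfrac d{dt}|G|=-h'\mathcal J,\qquad \mathcal J\ge c|G|.$$

For (1), take $h$ zero on $I$ and positive elsewhere. The flow pushes $X$ out of every compact subset of the complement of the stop. So it is a cofinal wrapping ([GPS] Section 2), and it never meets $Y$ at infinity.

For (2), take $h$ with a single zero outside $I'$, at which $h'<0$. The flow moves any Lagrangian avoiding $\mathfrak f_{I'}$ into an arbitrarily thin sector about this zero. As the zero can be chosen freely, the functor is essentially surjective, and it is fully faithful by (1). ∎

Thus the categories $\mathcal A_\theta$ form a local system on the circle. A family of Lagrangians $L_\theta$ avoiding $\mathfrak f_\theta$ is a flat section. We denote by $T_\theta$ the counterclockwise transport through the angle $\theta$.

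**3.5.** Let $F_b$ ($b\in B$) be a miniversal unfolding. If $F_b$ is Morse, then replacing $F$ by $F_b$ near $0$ makes $G$ a Lefschetz fibration, and $\mathfrak f_\theta$ is a fibre at infinity. So $\mathcal A_\theta$ is the Fukaya–Seidel category of $F$. We use its standard description ([S] Sections 16–18, [GPS] Corollary 1.17), which is as follows.

Take a critical point, and a path from its value to infinity that avoids the other critical values and ends in a direction other than $\theta$. Its thimble $L$, with a grading, is an object of $\mathcal A_\theta$. This object is locally constant in $b$, $\theta$ and the path. The grading is a real number $g(L)$ such that the volume form has argument $\pi g(L)$ on the oriented tangent space of $L$ at the critical point. We have $g(L[1])=g(L)-1$.

(a) A distinguished system of paths, numbered counterclockwise from the stop, gives a full exceptional collection $L_1,\dots,L_\mu$. For $i<j$, we have $\mathrm{Hom}^*(L_j,L_i)=0$, and $\mathrm{Hom}^*(L_i,L_j)$ is the Floer cohomology of the two vanishing cycles.

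(b) Moving the path of $L_i$ across the critical value of an adjacent $L_j$, with $g(L_i)$ unchanged, is a mutation. It does not change $L_i$ modulo the subcategory generated by $L_j$.

(c) Sending thimbles to their oriented classes identifies $K_0(\mathcal A_\theta)$ with the $N$-th homology of the Milnor ball relative to the Milnor fibre.

## 4. Stability conditions

In this section, we prove Theorem 4.1, which is used in the next section.

**Theorem 4.1.** *Let $X\in\mathcal A_{\theta_1}$, $Y\in\mathcal A_{\theta_2}$ and $\varepsilon>0$. There is a $C$ such that, for all $\theta\ge0$ with $\theta_2+\theta\equiv\theta_1 \bmod 2\pi$,*
$$\mathrm{Hom}^j(X,T_\theta Y)=0\qquad\text{for } j<(\alpha-\varepsilon)\theta/\pi-C.$$

**4.2.** Stability conditions are those of [B], with the support property $\|E\|\le C|Z(E)|$ for a norm on $K_0$. We conjugate the usual convention, so that a semistable object of phase $\phi$ has $Z\in\mathbf R_{>0}e^{-i\pi\phi}$.

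A *lift* of a family of central charges is a continuous family of stability conditions with these charges. By [B] Theorems 1.2 and 7.1, lifts exist locally, and two lifts over a connected set which agree at one point agree everywhere. Further, if $|Z'(E)/Z(E)-1|$ is uniformly small on semistable objects, there is a unique nearby stability condition with charge $Z'$.

We also use the following fact.

$(*)$ If $\sigma'$ is close enough to $\sigma$, then the $\sigma'$-semistable objects of mass below a given bound are $\sigma$-semistable.

Indeed, their $\sigma$-semistable factors lie in finitely many classes and have nearly equal phases, hence equal phases. Applying $(*)$ to the $\sigma'$-stable factors of a $\sigma$-stable object, we see that stability of an object is an open condition.

**Lemma 4.3.** *Let $\sigma_w$ be a lift of a holomorphic family $Z_w$ on a closed disc. Let $\Theta(w,v)$ be a smooth real function, convex in $v\in K_0\otimes\mathbf C$. Put $\Theta_E(w)=\Theta(w,[E]/Z_w(E))$. Let $M$ be the supremum of $\Theta_E(w)$ over the pairs $(w,E)$ with $E$ semistable for $\sigma_w$. Assume that $M$ exceeds the supremum over such pairs with $w$ on the boundary. Then there are pairs with $w$ interior, $\Theta_E(w)$ arbitrarily close to $M$, and $\Delta\Theta_E(w)\le0$.*

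*Proof.* For $\eta>0$, maximize $\Theta_E(w)-\eta\log|Z_w(E)|$. By the support property, the first term is bounded and $|Z_w(E)|$ is bounded below. Hence only finitely many classes matter, and the maximum is attained by $(*)$.

The vector $[E]/Z_w(E)$ is a convex combination of the corresponding vectors of the stable factors of $E$, and these have no larger mass. So the maximum is attained with $E$ stable. As $\eta\to0$, the value $\Theta_E(w)$ tends to $M$, and so $w$ is interior. Since $E$ is stable near $w$ and $\log|Z_w(E)|$ is harmonic, we get $\Delta\Theta_E(w)\le0$. ∎

**4.4.** We define the central charge. Let $D$ be the Milnor disc. The Brieskorn lattice of $(F_b)$ is a coherent sheaf on $D\times B$, equal to the cohomology bundle of the fibres outside the discriminant ([G]). After shrinking $B$, extend it to $\mathbf P^1\times B$ by this flat bundle and a Deligne extension at $\infty$.

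After a twist at $\infty$ and a further shrinking of $B$, it is generated by global sections. Hence there is a relative $N$-form $\Omega$ with $\Omega(0)=dx_1\wedge\dots\wedge dx_N$ whose periods $I_\delta(u)=\int_\delta\Omega/dF_b$ continue to all regular values $u\in\mathbf C$, with moderate growth. From now on we measure $g(L)$ by $\Omega$.

Write $\lambda=\Lambda e^{i\theta}=e^w$. For a relative cycle $\Gamma$ with boundary in the fibre over $u_0\in\mathbf R_{>0}e^{-i\theta}$, put
$$Z_{\lambda,b}(\Gamma)=\int_\Gamma e^{-\lambda F_b}\Omega+\int_{u_0}^{\infty e^{-i\theta}}e^{-\lambda u}I_{\partial\Gamma}(u)\,du .$$
This is a holomorphic family of central charges on the local system $\mathcal A=\mathcal A_{\pi-\theta}$.

For $b=0$, the periods are finite sums of terms $u^{\beta-1}(\log u)^l$ with $\beta\ge\alpha$ ([Ma]). Hence
$$P(\partial_w)Z_{\lambda,0}=0 \tag{1}$$
for a monic polynomial $P$ whose roots are real and at most $-\alpha$.

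Let $\Sigma\subset B$ be the set of $b$ for which the critical points in some singular fibre are not of type $A_1$, $2A_1$ or $A_2$. By versality, $\Sigma$ has codimension at least $2$.

**Proposition 4.5.** *Over a compact subset of $B\smallsetminus\Sigma$, the family $Z_{\lambda,b}$ has a lift for all large $|\lambda|$, single-valued in $\lambda$.*

We prove this in 4.6–4.9.

**4.6.** Call $(\theta,b)$ *generic* if $F_b$ is Morse and the numbers $\mathrm{Im}(e^{i\theta}u)$, for its $\mu$ critical values $u$, are distinct. The rays $u+\mathbf R_{\ge0}e^{-i\theta}$ then give the *straight thimbles*. They form an exceptional collection, ordered by $\mathrm{Im}(\lambda u)$. We normalize lifts by the following condition.

(N) For each generic $(\theta,b)$ and for $\Lambda\to\infty$, every straight thimble $L$ is stable of phase $\mathrm{Im}(\lambda u)/\pi-g(L)+o(1)$.

This agrees with the stationary phase expansion of $Z(L)$. For large $\Lambda$, shift the straight thimbles so that these phases lie in an interval of length one. Then there is no $\mathrm{Hom}^{\le1}$ between distinct ones, so they are the simple objects of a heart. Therefore (N) determines the stability condition for large $\Lambda$, and two lifts satisfying (N) agree where both are defined. It is thus enough to construct a lift with (N) for $(\theta,b)$ in a small neighborhood $U$ of a given $(\theta_0,b_0)$, $b_0\notin\Sigma$, and for $\Lambda$ large.

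Let $u_1,\dots,u_r$ be the distinct critical values of $F_{b_0}$, and put $v_j=e^{i\theta_0}u_j$. Number them by increasing $\mathrm{Im}\,v_j$, and by decreasing $\mathrm{Re}\,v_j$ when the imaginary parts coincide. For $\theta_1$ slightly smaller than $\theta_0$, the rays $u_j+\mathbf R_{\ge0}e^{-i\theta_1}$ are disjoint and come in this order.

For Morse $F_b$ with $b$ near $b_0$, let $\mathcal B_j$ be generated by the thimbles which start near $u_j$ and follow the $j$-th ray. By 3.5, it is independent of $b$, and $\mathcal A=\langle\mathcal B_1,\dots,\mathcal B_r\rangle$ is a semiorthogonal decomposition into admissible subcategories. Each $\mathcal B_j$ is the derived category of the quiver $A_1$, $2A_1$ or $A_2$. Indeed, the two vanishing cycles are disjoint in the second case and meet once transversally in the third.

Put $\mathcal N_j=\langle\mathcal B_1,\dots,\mathcal B_j\rangle$. For a straight thimble $L$ starting near $u_j$, let $L^\circ\in\mathcal B_j$ be obtained by following the straight path out of a small disc about $u_j$, and then the $j$-th ray. The two paths differ by crossing critical values near $u_i$ with $i<j$. By 3.5 (b), we have $L\in\mathcal N_j$, and $L\cong L^\circ$ in $\mathcal N_j/\mathcal N_{j-1}=\mathcal B_j$.

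**Lemma 4.7.** *Let $\varepsilon>0$. If $U$ is small and $\Lambda$ is large, the restriction of $Z$ to $\mathcal B_j$ has a lift $\sigma_j$ with the following properties.*

(1) *The objects $L^\circ$ satisfy* (N).

(2) *Fix representatives of the finitely many indecomposable objects of $\mathcal B_j$ up to shift. If one of them, $E$, is stable of phase $\phi$, then*
$$\big|\log|Z(E)|+\Lambda\,\mathrm{Re}\,v_j\big|\le\varepsilon\Lambda,\qquad|\pi\phi-\Lambda\,\mathrm{Im}\,v_j|\le\varepsilon\Lambda .$$

*Proof.* For $A_1$ and $2A_1$, this is the stationary phase formula. Consider $A_2$. The indecomposable objects form a sequence $E_l$ ($l\in\mathbf Z$), with $E_{l+3}=E_l[1]$ and exact triangles $E_l\to E_{l+1}\to E_{l+2}$. Any masses and any phases $\phi_l<\phi_{l+1}$ for $E_l,E_{l+1}$ determine a stability condition in which these two are stable. In it, $E_{l+2}$ is stable if and only if $\phi_{l+1}-\phi_l<1$.

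In local coordinates, $F_b=u(b)+z_1^3/3-a(b)z_1+\sum_{l>1}z_l^2$, where $a$ is a submersion vanishing at $b_0$. Let $Z^0$ be the integral of $e^{-\lambda F_b}$ for this model, with $\Omega$ replaced by its value at the critical point of $F_{b_0}$. Put $\zeta=\lambda^{2/3}a(b)$ and $\omega=e^{2\pi i/3}$. Up to signs and a common factor $c_0e^{-\lambda u(b)}\lambda^{1/6-N/2}$, the values $Z^0(E_l)$ are the three functions $A_l(\zeta)=\omega^l\mathrm{Ai}(\omega^l\zeta)$. Their sum is zero.

We first lift $Z^0$. The rays $\arg\zeta\in\frac{2\pi}3\mathbf Z$ cut out three sectors. By symmetry, consider the one containing the negative axis. There $A_1$ and $A_2$ have no zeros, and they belong to the two thimbles $L^\circ$. Let $h=\frac1\pi\arg(-A_1/A_2)$, with $h(0)=1/3$.

On the positive axis, the three functions are $\mathrm{Ai}$ and $-\frac12(\mathrm{Ai}\mp i\,\mathrm{Bi})$, with $\mathrm{Ai},\mathrm{Bi}>0$. So no two of them are proportional over $\mathbf R$ on any of the three rays, and $0<h<1$ on the boundary of the sector. By the asymptotics of $\mathrm{Ai}$, the harmonic function $h$ is bounded below and tends to $+\infty$ in the interior directions. Hence $h>0$ on the sector.

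Write the exceptional pair of thimbles, after shifts, as $(E_l,E_{l+1})$. It is ordered by $\mathrm{Im}(\lambda u)$, so the argument of $Z^0(E_l)/Z^0(E_{l+1})$ tends to $+\infty$. This ratio is therefore $-A_1/A_2$, and not its inverse. Thus $\phi_{l+1}-\phi_l=h$ defines a lift on the sector. All $E_l$ are stable on the boundary rays, so the three lifts glue to a lift $\sigma^0$ for all $\zeta$.

The phase of $L^\circ$ differs from the one in (N) by an even integer, up to a small error. When $\zeta$ crosses a ray, the thimble of smaller mass is unchanged. By 3.5 (b), the other passes between two consecutive $E_l$, whose phases differ there by $o(1)$. So the integer does not jump. A turn around $\zeta=0$ exchanges the two critical points, so the integer is the same for both. We make it zero by an even shift.

For large $|\zeta|$, the object belonging to $A_0$ is unstable when $|\arg(-\zeta)|\le\pi/6$, since $h>1$ there. Thus a stable object stays away from the zeros of its Airy function. The uniform saddle point estimate ([CFU]) then gives $Z(E)/Z^0(E)=1+o(1)$ for all $\sigma^0$-stable $E$, as $U$ shrinks and $\Lambda\to\infty$. By 4.2, we obtain a lift $\sigma_j$ of $Z$ close to $\sigma^0$. It inherits (1), and (2) follows from $|\zeta|^{3/2}=\Lambda|a(b)|^{3/2}$. ∎

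**4.8.** We glue the $\sigma_j$. Modulo $\mathbf Z$, their stable objects have at most $2\mu$ phases. Call $\phi\in\mathbf R$ *admissible* if its distance from all phases is greater than $1/(8\mu)$. Such $\phi$ exist. Let $\mathcal H_j$ be the heart of $\sigma_j$ with phases in $(\phi,\phi+1]$.

By descending induction on $i$, we give $\mathcal C_i=\langle\mathcal B_i,\dots,\mathcal B_r\rangle$ the unique t-structure for which the inclusion $\mathcal B_i\to\mathcal C_i$ and the projection $\mathcal C_i\to\mathcal C_{i+1}$ are t-exact ([BBD] Section 1.4). Its heart has finite length. Its simple objects are those of $\mathcal H_i$ and the intermediate extensions
$$\mathrm{Cone}(\tau_{\le0}\,\iota^!L'\to L').$$
Here $L'$ is a simple object for $\mathcal C_{i+1}$, and $\iota^!$ is the right adjoint of the inclusion of $\mathcal B_i$. Let $\mathcal H^\phi$ be the resulting heart in $\mathcal A$.

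A truncation of an indecomposable object of $\mathcal B_i$ is zero, or the object itself, or its first Harder–Narasimhan factor. Hence, by induction, all these simple objects belong up to shift to a finite set, which is independent of $\lambda$, $b$ and $\phi$.

Suppose that $L'$ comes from a simple object $E$ of $\mathcal H_j$. By Lemma 4.7 (2), its shift relative to the finite set is $\phi-\Lambda\,\mathrm{Im}\,v_j/\pi+O(\varepsilon\Lambda)$. There are two cases.

- If $\mathrm{Im}\,v_i<\mathrm{Im}\,v_j$, all phases of $\iota^!L'$ are far below $\phi$, and the truncation is zero.
- If $\mathrm{Im}\,v_i=\mathrm{Im}\,v_j$, then $\mathrm{Re}\,v_i>\mathrm{Re}\,v_j$, and the truncation has central charge $O(e^{-c\Lambda}|Z(E)|)$.

So each simple object of $\mathcal H^\phi$ has central charge $Z(E)(1+O(e^{-c\Lambda}))$ for a simple object $E$ of some $\mathcal H_j$. Since $\phi$ is admissible, $Z$ and $\mathcal H^\phi$ define a stability condition $\sigma^\phi$, with $\mathcal H^\phi$ as its heart of phases $(\phi,\phi+1]$.

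We show that $\sigma^\phi$ is independent of $\phi$. Let $\phi<\phi'<\phi+1$ be admissible. Gluing preserves inclusions of aisles. So $\mathcal H^{\phi'}$ is the tilt of $\mathcal H^\phi$ at the torsion pair
$$\mathcal T=\mathcal H^\phi\cap\mathcal H^{\phi'},\qquad \mathcal F=\mathcal H^\phi\cap\mathcal H^{\phi'-1}.$$
Nonzero objects of $\mathcal T$ have phase $>\phi'$, and those of $\mathcal F$ have phase $\le\phi'$. As $\mathcal T$ is closed under quotients and $\mathcal F$ under subobjects, this is the torsion pair of $\sigma^\phi$ at $\phi'$. Hence $\sigma^\phi=\sigma^{\phi'}$.

For fixed admissible $\phi$, the hearts $\mathcal H_j$ are locally constant in $(\lambda,b)$. So we have obtained a lift.

**4.9.** We check (N). Let $(\theta,b)$ be generic and $\Lambda$ large. Let $\mathcal H'$ be the heart whose simple objects are the straight thimbles, shifted so that the phases in (N) lie in $(\phi,\phi+1]$.

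Each $\mathcal N_j$ is generated by some of these simple objects. Hence $\mathcal H'$ induces t-structures on all $\mathcal N_j/\mathcal N_i$, and the inclusions and projections are t-exact. The induced heart on $\mathcal B_j$ is generated by shifts of the $L^\circ$, so it is $\mathcal H_j$ by Lemma 4.7 (1). By the uniqueness of gluing, $\mathcal H'=\mathcal H^\phi$. This proves (N), and Proposition 4.5 follows.

**4.10.** We extend the lift to $b=0$. We may assume $0\in\Sigma$. Take a plane in $B$, with coordinates $(b_1,b_2)$, which meets $\Sigma$ only at $0$. For small $\rho$, consider the discs $D_t=\{|b_1|\le\rho,\ b_2=t\}$, $0\le t\le\rho$. For large $|\lambda|$, Proposition 4.5 gives a lift on $D_\rho$ and on all the circles $\partial D_t$.

Fix such a $\lambda$. The set of $t$ for which the lift extends from $\partial D_t$ to $D_t$ is open and nonempty. For such $t$, apply Lemma 4.3 to $\Theta=\|v\|^2+|b_1|^2$ with a Hermitian norm. Since $\Theta_E$ is strictly subharmonic, its supremum is the supremum over the boundary. So the constant in the support property is bounded on $D_t$, independently of $t$. By 4.2, the set of $t$ is also closed, and hence contains $0$.

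We obtain a lift $\sigma_w$ of $Z_w=Z_{\lambda,0}$ on a half plane $\mathrm{Re}\,w>w_0$. By uniqueness, it is continuous in $w$ and single-valued in $\lambda$.

**Lemma 4.11.** *Let $\varepsilon>0$. If $\mathrm{Re}\,w$ is large, every $\sigma_w$-semistable $E$ satisfies $\mathrm{Re}\,\partial_w\log Z_w(E)\le-\alpha+\varepsilon$.*

*Proof.* We may assume that $P$ in (1) has degree $r+1\ge2$. Put $y_j=\partial_w^jZ_w(E)/Z_w(E)$ and $y=(y_1,\dots,y_r)$. Then $y$ is linear in $[E]/Z_w(E)$, and
$$y_j'=y_{j+1}-y_1y_j\qquad(1\le j\le r).$$
By (1), $y_{r+1}$ is an affine function of $y$ with constant coefficients.

We first bound $y$. On a closed unit disc with centre $w_1$ in the half plane, put $\delta=\tau(1-|w-w_1|^2)$, $x_j=\delta^jy_j$ and $\Theta=\sum_{j\le r}|x_j|^2$. Suppose that $\sup\Theta=2$ for a small $\tau$. Lemma 4.3 gives a pair with $1\le\Theta\le2$ and $\Delta\Theta\le0$. There we have
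$$\delta\,\partial_wx_j=x_{j+1}-x_1x_j+O(\tau),\qquad x_{r+1}=O(\tau),\qquad\delta^2\Delta x_j=O(\tau).$$
When $x_{r+1}=0$, the expressions $x_{j+1}-x_1x_j$ vanish simultaneously only at $x=0$. So $\delta^2\Delta\Theta\ge c-C\tau$, a contradiction if $\tau\le\tau_0$ for a constant $\tau_0$. By continuity in $\tau$, we get $\sup\Theta<2$ for $\tau=\tau_0$. Hence $|y|\le C$ for all semistable objects on $\mathrm{Re}\,w>w_0+1$.

Next take a disc of large radius $A$ and centre $w_1$ in this half plane, and put
$$\Theta=\mathrm{Re}\,y_1+\varepsilon|y|^2-|w-w_1|^2/A.$$
Lemma 4.3 gives a pair at which $\Theta$ is within $\varepsilon$ of its supremum and $\varepsilon|y'|^2\le1/A$. At a zero of $y'$, we have $y_j=y_1^j$ and $P(y_1)=0$, so that $y_1\le-\alpha$. By compactness, $\sup\Theta\le-\alpha+C\varepsilon$ if $A$ is large. Evaluating at $w_1$ proves the lemma. ∎

**4.12.** We prove Theorem 4.1. Fix $\mathrm{Re}\,w$ large. The transport $T_\theta$ corresponds to decreasing $\mathrm{Im}\,w$ by $\theta$. By Lemma 4.11, the phase of a semistable class then decreases at a rate of at least $(\alpha-\varepsilon)/\pi$.

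The largest phase $\phi^+(T_\theta Y)$ is continuous in $\theta$. By $(*)$, near each $\theta$ it is given by the phases of finitely many classes which are semistable at $\theta$. Hence
$$\phi^+(T_\theta Y)\le\phi^+(Y)-(\alpha-\varepsilon)\theta/\pi .$$
If $\mathrm{Hom}^j(X,T_\theta Y)\ne0$, then $j\ge\phi^-(X)-\phi^+(T_\theta Y)$. Since $\sigma_w$ is single-valued in $\lambda$, the number $\phi^-(X)$ does not depend on $\theta$. ∎

## 5. Cohomology of real jets

We prove Theorem 2.4. Fix $m$. The constants in 5.1 and 5.3–5.6 may depend on $m$.

**5.1.** For large $R$, consider the Hamiltonian
$$H_\theta=R\,\mathrm{Re}(e^{-im\theta}G)-|x|^2/2\pi\qquad(0\le\theta\le\pi).$$
Let $L$ be the image of $\mathbf R^N$ under its flow, graded by continuation. A *chord* is a trajectory with both ends on $\mathbf R^N$. Writing $x=\xi+i\eta$, its action is $\int(H\,d\theta-\eta\,d\xi)$.

Along a trajectory, the function $g=\mathrm{Im}(e^{-im\theta}G)$ satisfies
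$$\dot g\le-cR|dG|^2+C|x||dG| \tag{2}$$
by Lemma 3.2. On a chord, $g$ vanishes at both ends, so $R\|dG\|_{L^2}\le C\|x\|_{L^2}$. The last inequality of Lemma 3.2 then gives $\|x\|_{L^2}\le CR^{-1/(e-1)}$.

The absolute value of the action is at most $CR\|x\|_{L^2}\|dG\|_{L^2}+C\|x\|_{L^2}^2$. Hence the chords lie in a compact set, and
$$|\text{action}|\le CR^{-2/(e-1)}. \tag{3}$$

**Lemma 5.2.** *For $\varepsilon>0$, there is a $C$ independent of $m$ such that, for $R$ large, $HF^j(\mathbf R^N,L)=0$ for $j<(\alpha-\varepsilon)m-C$.*

*Proof.* For $0\le\nu\le1$, define $L_\nu$ like $L$, using the Hamiltonian $R\,\mathrm{Re}(e^{-i\nu m\theta}G)-\nu|x|^2/2\pi$. The inequality (2) holds for this family. So $\mathrm{Im}(e^{-i\nu m\pi}G)<0$ on $L_\nu$ at infinity, and $L_\nu$ avoids $\mathfrak f_{\pi+\nu m\pi}$. Thus $L=T_{m\pi}L_0$.

Let $\psi_t$ be the flow of $\mathrm{Re}\,G$. Then $L_0\cong\psi_1(\mathbf R^N)$ in $\mathcal A_\pi$. Put $X=\psi_{\mp1}(\mathbf R^N)$, with the sign $-$ for even $m$ and $+$ for odd $m$. The isotopy from $\mathbf R^N$ to $X$ stays in $\mathrm{Im}(e^{-im\pi}G)\ge0$, and so misses $L$ at infinity. By Lemma 3.4 (1),
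$$HF^j(\mathbf R^N,L)=\mathrm{Hom}^j_{\mathcal A_{(m+1)\pi}}(X,T_{m\pi}\psi_1(\mathbf R^N)).$$
Apply Theorem 4.1. ∎

**5.3.** We cut off $H$. Let $\chi:\mathbf C^N\to[0,1]$ be smooth, compactly supported, and equal to $1$ on the unit ball. For $0<\kappa<1$ and $\rho$ large, put
$$H'=\chi(x/\rho)H-\kappa\rho^2(1-\chi(x/\rho)).$$
We claim that, for generic $\kappa$ and large $\rho$, the chords of $H'$ with action in $[-1,1]$ are those of $H$.

As $\rho\to\infty$, the function $\rho^{-2}H'(\rho x)$ converges in $C^1$ to $\chi H_\infty-\kappa(1-\chi)$, where $H_\infty$ is the homogeneous extension of $H$ from infinity. By 5.1, $H_\infty$ has no nonzero chord. So a nonzero chord of the limit meets $\{\chi<1\}$.

Regard the action as a function of $\kappa$ and of the initial point in $\mathbf R^N$. At such a chord, its differential is $-\big(\int(1-\chi)d\theta\big)\,d\kappa\neq0$. Hence a nonzero chord of action zero is a critical point of $\kappa$ on the smooth zero level of the action. By Sard's theorem, there is none for generic $\kappa$. Therefore chords of $H'$ with bounded action tend to $0$ after the rescaling, and lie where $H'=H$. This proves the claim.

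Let $L'$ be the image of $\mathbf R^N$ under the flow of $H'$. The vector fields have linear growth, uniformly in $\rho$. So $L'$ coincides with $L$ on any given ball once $\rho$ is large. Since $L$ is cylindrical, the monotonicity lemma confines holomorphic strips of area at most $1$ between the chords of $H$ to a ball independent of $\rho$. Thus, in an action window inside $(-\frac12,\frac12)$ which contains the actions of all chords of $H$, the Floer cohomology of $(\mathbf R^N,L')$ is $HF^*(\mathbf R^N,L)$.

**5.4.** We write down a generating function. As $H'$ is constant outside a compact set, we regard it as a Hamiltonian on the cotangent bundle of a large torus. Divide $[0,\pi]$ into $M$ equal steps, with $M$ large. Let $s_j(\xi,\eta)=\frac\pi MH'_{\pi j/M}(\xi,\eta)+O(M^{-2})$ be the generating function of the $j$-th step, normalized by the Hamilton–Jacobi equation. Put
$$S=\sum_{j=1}^Ms_j(\xi_{j-1},\eta_j)-\sum_{j=1}^M\eta_j\cdot(\xi_j-\xi_{j-1}).$$
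Up to sign, this is Chaperon's generating function of $L'$, with base variable $\xi_M$ ([Ch]). Its critical values are the actions, and its quadratic part has index $NM$.

We use the comparison theorem of [V], [MO]. For regular values $a<a'$, it identifies $H_{NM+l}(\{S<a'\},\{S\le a\})$ with the Floer group in the window $(a,a')$, in degree $\pm l$ up to a shift depending only on $N$.

Let $V$ be the space of Laurent polynomials $\gamma=\sum_{|l|\le M}\gamma_lt^l$ with $\gamma_l\in\mathbf R^N$. Put $h=\pi/(M+1)$, and make the linear change of variables
$$\xi_j=\mathrm{Re}\,\gamma(e^{i(j+1/2)h})\quad(0\le j\le M),\qquad\eta_j=\mathrm{Im}\,\gamma(e^{ijh})\quad(1\le j\le M).$$
By the orthogonality of the discrete sine functions,
$$-\sum\eta_j\cdot(\xi_j-\xi_{j-1})=\sum q_l|\gamma_l|^2,\qquad q_l=(M+1)\sin(lh/2).$$
Here $1\le q_l/l\le\pi/2$ for $l\neq0$.

Put $\|\gamma\|^2=\sum|q_l-\frac12||\gamma_l|^2$. This norm is equivalent to the $H^{1/2}$ norm on the circle, uniformly in $M$. Write $\gamma=\gamma_++\gamma_-$, where $\gamma_+$ has the terms with $l\ge1$ and $\gamma_-$ those with $l\le0$. Define $W(\gamma)$ on $V$ as the coefficient of $t^m$ in $F(\gamma(t))$, and put $\mathsf w=\pi RW$.

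Since $H'$ is Lipschitz and $\|\dot\gamma\|_{L^2}\le CM^{1/2}\|\gamma\|$, the sum $\sum s_j$ tends to $\int_0^\pi H'_\theta(\gamma(e^{i\theta}))\,d\theta$ as $M\to\infty$, uniformly for bounded $\|\gamma\|$. For each large $l$, we have
$$\big|H'_\theta-R\,\mathrm{Re}(e^{-im\theta}F)+|x|^2/2\pi\big|\le C_lR|x|^l\quad\text{on }\mathbf C^N,$$
with $C_l$ independent of $R$ and $\rho$. Since $H^{1/2}\subset L^l$, we get
$$S(\gamma)=\|\gamma_+\|^2-\|\gamma_-\|^2+\mathsf w(\gamma)+O(R\|\gamma\|^l)+o(1).$$

Now fix $A>\max(m,e)$ and $l>A+2$. Take $\tau$ small and $R=\tau^{-A}$, then $\rho$ large, and then $M$ large. We obtain
$$\big|S-\|\gamma_+\|^2+\|\gamma_-\|^2-\mathsf w\big|\le\tau^2\qquad\text{for }\|\gamma\|\le10\tau . \tag{4}$$
By (3), the window $(-\tau^2,3\tau^2)$ contains the actions of all chords of $H$. Put
$$\mathcal X=\{-\tau^2\le S<3\tau^2\},\qquad \mathcal Y=\{\gamma\in J_m\mid W\ge0\}.$$

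**Lemma 5.5.** *If $H^i_c(\mathcal Y)\ne0$ and $\tau$ is small, then $H_c^{i+N(M-m)}(\mathcal X)\ne0$.*

*Proof.* Fix $0\neq y\in H^i_c(\mathcal Y)$. Let $V'\subset V$ be defined by $\gamma_l=0$ for $l>m$. Put
$$\mathcal C'=\{\gamma\in V'\mid\|\gamma_+\|<\tau,\ \|\gamma_-\|\le3\tau,\ \mathsf w\ge-3\tau^2\},\qquad\mathcal C=\mathcal C'\cap\{\mathsf w<\tau^2\}.$$
Restriction to $\mathcal C\cap\mathcal Y$, followed by extension by zero, gives a map $H^i_c(\mathcal C)\to H_c^i(\mathcal Y)$. We first show that $y$ is in its image.

On $V'$, the function $W$ depends only on the $\gamma_l$ with $-m\deg F\le l\le m$. Let $V''$ be the space of these coefficients. It is independent of $M$. The set $\mathcal Y$ is the decreasing intersection, as $\delta\to0$, of the closed sets
$$\mathcal D_\delta=\{\gamma\in V''\mid|\gamma_-|\le\delta,\ W\ge-\delta\}.$$
So $y$ extends to a compactly supported class on some $\mathcal D_\delta$.

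For $0<u<1$, the substitution $\gamma(t)\mapsto\gamma(ut)$ acts trivially on $H_c^*(\mathcal Y)$. It multiplies $W$ by $u^m$, shrinks $\gamma_+$ by a factor of at most $u$, and does not shrink $\gamma_-$. Take for $u$ a small fixed multiple of $\tau$. We get an extension of $y$ to $\{|\gamma_-|\le\delta,\ W\ge-\delta u^m\}$ with support in $\|\gamma_+\|<\tau$. For small $\tau$, the set $\mathcal C'$ projects properly into the part $\|\gamma_+\|<\tau$ of this set, because $R\ge\tau^{-m}$. So $y$ comes from $H^i_c(\mathcal C')$.

On $\mathcal C'\smallsetminus\mathcal C$, we have $\gamma_+\ne0$. Apply the same substitution with $u\ge1$ until $\|\gamma_+\|=\tau$. This defines a map on $\mathcal C'\smallsetminus\mathcal C$ whose nonempty fibres are half-open intervals. So $H^*_c(\mathcal C'\smallsetminus\mathcal C)=0$, and $y$ comes from $H^i_c(\mathcal C)$.

Next we factor the map through $\mathcal X$. By (4), we have $S<3\tau^2$ on $\mathcal C$, so $\mathcal C\cap\mathcal X$ is closed in $\mathcal C$. By (4) again, we have $\|\gamma_-\|<2\tau$ and $\mathsf w>-3\tau^2$ on $\mathcal C\cap\mathcal X$, so this set is open in $\mathcal X\cap V'$. With the Gysin map of $V'\subset V$, of codimension $d=N(M-m)$, we obtain
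$$H^i_c(\mathcal C)\to H^i_c(\mathcal C\cap\mathcal X)\to H^i_c(\mathcal X\cap V')\to H^{i+d}_c(\mathcal X).$$

Let $\mathcal Y_M=\{\gamma_-=0,\ W\ge0\}=\mathcal Y\times\mathbf R^d$, and let $\mathcal O=\mathcal X\cap\mathcal Y_M\cap\{\|\gamma\|<2\tau\}$. By (4), on $\mathcal Y_M$ we have $S\ge-\tau^2$ for $\|\gamma\|\le2\tau$, and $S\ge3\tau^2$ for $\|\gamma\|=2\tau$. So $\mathcal O$ is closed in $\mathcal X$ and open in $\mathcal Y_M$. We obtain
$$H^{i+d}_c(\mathcal X)\to H^{i+d}_c(\mathcal O)\to H^{i+d}_c(\mathcal Y_M)\cong H^i_c(\mathcal Y).$$

Gysin maps commute with restriction to closed sets and with extension from open sets. Also $\mathcal C\cap\mathcal Y\subset\mathcal O$. Hence the composite of the two displayed maps is the map considered first, whose image contains $y$. ∎

**5.6.** We finish the proof of Theorem 2.4. Suppose that $H^i_c(\mathcal Y)\ne0$. The set $\mathcal X$ is a manifold with boundary, of dimension $N(2M+1)$. By Lemma 5.5 and Poincaré–Lefschetz duality,
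$$H_{NM+N+Nm-i}(\{S<3\tau^2\},\{S\le-\tau^2\})\ne0 .$$
By 5.3 and 5.4, $HF^j(\mathbf R^N,L)\neq0$ for some $j$ which differs from $\pm(Nm-i)$ by an amount bounded in terms of $N$. Since $i\le Nm$, Lemma 5.2 gives $Nm-i\ge(\alpha-\varepsilon)m-C$, with $C$ independent of $m$. ∎

## 6. Poles

We prove Theorem 2.2 and Corollary 2.3.

**6.1.** Let $\kappa$ be a finitely generated subfield of $\mathbf C$, let $f$ have coefficients in $\kappa$, let $x\in\kappa^n$ be a zero of $f$, and let $z\in\kappa^\times$. Let $\mathcal R$ be the Grothendieck ring of mixed $2$-adic representations of $\mathrm{Gal}(\bar\kappa/\kappa)$. It is graded by weights, and we write $\deg$ for the largest weight which occurs. For a variety $X$, let $[X]\in\mathcal R$ be the class of its cohomology with compact supports. Put $\mathbf L=[\mathbf A^1]$.

On the space $\mathbf A^{mn}$ of $m$-jets at $x$, let $W_m$ be the coefficient of $t^m$ in $f(\gamma(t))$. Put
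$$D_m=([W_m=z]-[W_m=0])\,\mathbf L^{-mn},\qquad D(T)=\sum_{m\ge1}D_mT^m .$$
Let $\mathcal Z(T)$ and $\mathcal Z^z(T)$ be the analogous series of the loci $\{\mathrm{ord}\,f(\gamma)=m\}$ and $\{f(\gamma)\equiv zt^m \bmod t^{m+1}\}$.

On the jets with $\mathrm{ord}\,f(\gamma)=j<m$, the substitution $t\mapsto t+at^{m-j+1}$ adds to $W_m$ the product of $ja$ and the leading coefficient. So these jets do not contribute to $D_m$. Hence
$$D=\mathcal Z^z-\frac{T-\mathcal Z}{1-T}. \tag{5}$$

Take an embedded resolution of $f$, with numerical data $(N_i,\nu_i)$ and open strata $E_I^\circ$. Put $t_i=\mathbf L^{-\nu_i}T^{N_i}$. By [DL2],
$$\mathcal Z=\sum_I[E^\circ_{I,x}](\mathbf L-1)^{|I|}\prod_{i\in I}\frac{t_i}{1-t_i},\qquad
\mathcal Z^z=\sum_I[\tilde E^\circ_{I,x,z}](\mathbf L-1)^{|I|-1}\prod_{i\in I}\frac{t_i}{1-t_i}. \tag{6}$$
Here $E^\circ_{I,x}$ is the part of $E_I^\circ$ over $x$. If locally $f=u\prod y_i^{N_i}$, then $\tilde E^\circ_{I,x,z}$ is its covering $u\,v^{\gcd(N_i)}=z$. Put $\Pi=(1-T)\prod_i(1-t_i)$. Then $\Pi D$ is a polynomial.

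For $\sigma>0$, call a series $g=\sum g_mT^m$ *$\sigma$-convergent* if $\deg g_m+2\sigma m\to-\infty$. Let $\deg_\sigma g$ be the maximum of these numbers. We always take $\sigma$ different from all $\nu_i/N_i$. Then each factor of $\Pi$ has a single dominant term, with invertible coefficient. So multiplication by such a factor adds its $\deg_\sigma$.

**Proposition 6.2.** *We have $\deg D_m\le2n-2m\,\tilde\alpha_x(f)$ for all $m$.*

*Proof.* If $x$ is a smooth point, then $D=0$. Assume first that $x$ is an isolated critical point, and take $x=0$. Regard $F=\mathrm{Re}\,f$ as a real polynomial in $N=2n$ variables. Its complexification is the Thom–Sebastiani sum of $f/2$ and its conjugate, and so has minimal exponent $2\tilde\alpha_x(f)$. By Theorem 2.4 and the universal coefficient theorem, for large $m$,
$$H^i_c(\{\mathrm{Re}\,W_m\ge0\},\mathbf Q)=0\qquad\text{for } i>i_m:=m(2n-2\tilde\alpha_x(f)+\varepsilon).$$

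By homogeneity, $RW_{m!}\mathbf Q$ is locally constant outside $0$. The groups above are the cohomology of the fibre of the specialization map from its stalk at $0$ to its stalk at $1$. Hence $R^iW_{m!}\mathbf Q$ is constant on $\mathbf C$ for $i>i_m$. The corresponding $2$-adic sheaves then come from $\mathrm{Spec}\,\kappa$, and their stalks at $0$ and $z$ cancel in $D_m$. The remaining cohomology groups have weights at most $i_m$. So $D$ is $\sigma$-convergent for all $\sigma<\tilde\alpha_x(f)$.

The coefficients in (6) have degree at most $2n$. Therefore $\deg_\sigma(\Pi D)\le2n+\deg_\sigma\Pi$, that is, $\deg_\sigma D\le2n$. Letting $\sigma$ tend to $\tilde\alpha_x(f)$ proves the assertion in this case.

In general, fix $m$. For $d>m$, add to $f$ a general form of degree $d$ centred at $x$. This makes the critical point isolated and does not change $D_m$. It changes the minimal exponent by at most $n/d$ ([MP] Section 6). Let $d\to\infty$. ∎

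**6.3.** We prove Theorem 2.2. We may assume $\alpha>0$. Fix a resolution over $k$. Write $\Pi=\Pi_1\Pi_2$, where $\Pi_2$ is the product of the $1-t_i$ with $\nu_i/N_i\ge\alpha$. The leading coefficient of $\Pi_1$ is invertible, so we can divide:
$$\Pi D=\Pi_1Q+Q',\qquad Q'\text{ of smaller degree in $T$ than }\Pi_1 .$$

Let $(x,z)$ be any point of the scheme $Y\times\mathbf G_m$, and let $\kappa$ be its residue field. We claim that $Q'=0$. Take $\sigma<\alpha$ close to $\alpha$. The series $g=\Pi_2D-Q$ is $\sigma$-convergent by Proposition 6.2, and $Q'=\Pi_1g$. The dominant term of $\Pi_1$ is its leading term. If $g\ne0$, the product of this term with the last dominant term of $g$ is not cancelled in $\Pi_1g$. This contradicts the bound on the degree of $Q'$.

The coefficients of $Q'$ are finitely many $\mathbf Z[\mathbf L^{\pm1}]$-linear combinations of $1$, $[E^\circ_{I,x}]$ and $[\tilde E^\circ_{I,x,z}]$. These combinations do not depend on $(x,z)$. By constructibility, their vanishing at the generic point of a subvariety gives the vanishing of their Frobenius traces on a dense open subset of an integral model of it. By noetherian induction, the traces vanish at all $(a,z)\in Y(\mathbf F_q)\times\mathbf F_q^\times$, once finitely many $p$ are excluded.

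Define rational functions $\mathcal Z$, $\mathcal Z^z$ and $D^z$ by (5) and (6), with $\mathbf L$ replaced by $q$ and the classes replaced by numbers of $\mathbf F_q$-points. We have shown that $\Pi_2D^z$ is a polynomial. So $D^z$ has no pole in $|T|<q^\alpha$.

For almost all $p$, the resolution has tame good reduction, and Denef's formula applies ([D] Theorems 3.3 and 3.4). It says that $\mathcal Z_a(s,\chi)=0$ unless $\chi$ factors through $\mathbf F_q^\times$, and that in this case
$$q^n\mathcal Z_a(s,\chi)=\sum_z\chi(z)\mathcal Z^z(T),\qquad T=q^{-s}.$$
For $\chi\ne1$, the right side equals $\sum_z\chi(z)D^z$. For $\chi=1$, it equals $\mathcal Z$, and (5) gives
$$(q-T)\mathcal Z=(q-1)T+(1-T)\sum_zD^z .$$
Hence there is no nontrivial pole with $\mathrm{Re}\,s>-\alpha$. ∎

**6.4.** We prove Corollary 2.3.

For (1), decompose $O^n$ into residue classes. A class at which the reduction of $f$ is not critical contributes zero for large $|z|$. If $p$ is large, then on any other class $f$ is congruent to a unique critical value $v$, and $v$ lies in $K$. Apply Theorem 2.2 to $f-v$. By Igusa's theorem ([D] Corollary 1.4.5), the integral over this class is, for large $|z|$, a finite linear combination of terms
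$$\psi(zv)\,\chi(\mathrm{ac}\,z)\,|z|^{s_0}(\log|z|)^l,$$
where $s_0$ is a nontrivial pole and $l\le n-1$. This proves (1).

For (2), a pole of the local topological zeta function is, for almost all $p$, a pole of $\mathcal Z_0(s,1)$ for some $K$ ([DL1] Théorème 2.2). Apply Theorem 2.2 with $Y=\{0\}$. ∎

**Remark 6.5.** The proof uses only the vanishing of cohomology in high degrees, so it gives no information on the poles to the left of $-\tilde\alpha(f)$. It also does not show that $-\tilde\alpha(f)$ is the real part of a pole. We expect the stability conditions of Section 4 to control the other poles as well. This would need a comparison between jets and Floer cohomology that is compatible with products.
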